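\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
\newtheorem*{thmgs}{Theorem GS}
\newtheorem*{corgs}{Corollary GS}
\newtheorem*{thmbw}{Theorem BW}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\epsilon{\varepsilon}
\def\kappa{\varkappa}
\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title{Optimal $k$-step nilpotent quadratic algebras\\ and the Anick conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An algebra with $n$ generators needs at least
$\frac{n^2}{4}\cos^{-2}\frac{\pi}{k+1}$ homogeneous quadratic relations
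in order to be $k$-step nilpotent. We prove that, over an infinite field,
the least integer satisfying this bound suffices for every $k\geq2$, as soon as
$n$ exceeds an absolute constant. Moreover, for these $n$ and any number of relations,
a generic quadratic algebra attains the Golod--Shafarevich bound in all
degrees. Thus the Anick conjecture holds for all but finitely many $n$.
\end{abstract}

\section{Introduction}

The Golod--Shafarevich theorem bounds the Hilbert series of an algebra from below in terms of the
numbers of its generators and relations. Anick \cite{ani1,ani2} conjectured that for quadratic
algebras the bound is always attained. We prove this when the number of generators is large,
with no restriction on the number of relations or on the degree.

In what follows $\K$ is an infinite field. For a real number $x$, we write $\{x\}$ for its
fractional part and $\|x\|$ for its distance to $\Z$. A {\it quadratic algebra} $A$ is given by $n$
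generators and $d$ homogeneous relations of degree 2. Its Hilbert series is
$H_A(t)=\sum_j(\dim A_j)t^j$. Power series are compared coefficientwise, and $|F|$ is obtained from a series $F$
by discarding all terms from the first non-positive one onwards.

\begin{definition} A quadratic algebra $A$ is {\it $k$-step nilpotent} if $A_k=0$.
\end{definition}

We use the theorem of Golod and Shafarevich \cite{gosh} in the following form.

\begin{thmgs} Every quadratic algebra $A$ with $n$ generators and $d$ relations satisfies
$H_A(t)(1-nt+dt^2)\geq1$.
\end{thmgs}

Write $(1-nt+dt^2)^{-1}=\sum a_jt^j$ and $\phi_k=\frac14\cos^{-2}\frac\pi{k+1}$. The numbers
$a_0,\dots,a_k$ are all positive exactly when $d<\phi_kn^2$, see \cite{popo,ns1}. Since
$H_A=(1+P)\sum a_jt^j$ with $P\geq0$, we get the next statement.

\begin{corgs} Suppose that $a_0,\dots,a_{k-1}>0$. Then $\dim A_j\geq a_j$ for $j\leq k$, and equality for $j=k$
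forces equality for all $j\leq k$. In particular, $A$ is not $k$-step nilpotent if $d<\phi_kn^2$.
\end{corgs}

The Anick conjecture says that $H_A=|(1-nt+dt^2)^{-1}|$ for some $A$. Anick proved it for
$d\leq\frac{n^2}4$ and for $d\geq\frac{n^2}2$. Iyudu and Shkarin \cite{na} extended the second range to
$d\geq\frac49(n^2+n)$. As for nilpotency, Wisliceny \cite{wis} found finite dimensional algebras with
$\lceil\frac{n^2+2n}4\rceil$ relations. In \cite{ns1} it is shown that $\phi_kn^2+O(n)$ relations suffice for
$k$-step nilpotency, and that $\lceil\phi_4n^2\rceil$ suffice when $k=4$ and $n$ is a Fibonacci number. The main
theorem of \cite{ns5} gives the exact value $\lceil\phi_5n^2\rceil=\lceil n^2/3\rceil$ for $k=5$, over
every field and for every $n$. Its proof relies on the rationality of $\phi_5$, and Question~5.1 of \cite{ns5} asks about
$k=4$ and $k\geq6$. We answer that question for large $n$, uniformly in $k$.

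\begin{theorem}\label{main} There is an absolute constant $n_0$ such that for every $n\geq n_0$ and every $k\geq2$
there is a $k$-step nilpotent $\K$-algebra with $n$ generators and $\lceil\phi_kn^2\rceil$
homogeneous quadratic relations.
\end{theorem}

This is the case $d=\lceil\phi_kn^2\rceil$ of a stronger result.

\begin{theorem}\label{anick} For every $n\geq n_0$ and $0\leq d\leq n^2$ there is a quadratic $\K$-algebra $A$ with
$n$ generators and $d$ relations such that $H_A(t)=|(1-nt+dt^2)^{-1}|$. For $d>\frac{n^2}4$, the relations with this property
form a non-empty Zariski open set.
\end{theorem}

The constant $n_0$ is effectively computable but very large. We prove nothing for smaller $n$ or for small finite fields.

We first let the relations depend on their position in a word, as in the study of
qudit chains \cite{mov,cm}, and solve this easier problem explicitly (Section~\ref{s3}). The solution tolerates a tiny rounding error,
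which is controlled by a lower bound for linear forms in logarithms. We then obtain the position-dependent relations as a
degeneration of a single set of relations (Sections~\ref{s4} and~\ref{s5}). Two ideas come from earlier work.
The real thresholds $c_t$ below are those of \cite{ns1}, where they are rounded to integers. The use of one relation through
different terms at different positions goes back to \cite{wis} and \cite{ns1}.

\section{Main lemmas}\label{s2}

Let $V$ be the span of the $n$ generators, which we call {\it letters}. We write $xy$ for $x\otimes y$ and speak of the first and the second
letter of this monomial. A {\it system} is a $d$-tuple of elements of $V\otimes V$, called its {\it members}. A {\it chain} is a sequence
${\bf R}=(R_1,\dots,R_{k-1})$ of systems. Put
$$
A_k({\bf R})=V^{\otimes k}\Big/\sum_{t=1}^{k-1}V^{\otimes(t-1)}\otimes{\rm span}\,R_t\otimes V^{\otimes(k-t-1)}.
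$$
For a constant chain this is the $k$-th component of a quadratic algebra.

A {\it module} is a pair $M=(M_0,M_1)$ of spaces with a linear map $M_0\otimes V\to M_1$. A system $R$ defines a map
$\partial_R:M_0\otimes\K^d\to M_1\otimes V$, in which the first factors of the members of $R$ act on $M_0$. It also defines the module
$F_RM=(M_1,{\rm coker}\,\partial_R)$. Applying $F_{R_1},\dots,F_{R_{k-1}}$ in turn to $(\K,V)$, we get a module whose second space is $A_k({\bf R})$.

\begin{lemma}\label{inj} Let $M^1=(\K,V),M^2,\dots,M^{k-1}$ be modules with $M^t_0\neq0$ and $M^t_0V=M^t_1$. Suppose that
$\partial_{R_t}$ is injective on $M^t$ for all $t$, and that for $t\leq k-2$ the module $M^{t+1}$ is a quotient of $F_{R_t}M^t$ by a submodule
of the form $(0,N)$. Then $\dim A_k({\bf R})=a_k$.
\end{lemma}

\begin{proof} Call a module $t$-good if all the maps $\partial$ are injective when $F_{R_t},\dots,F_{R_{k-1}}$ are applied to it in turn.
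Every module is $k$-good. Direct summands of $t$-good modules are $t$-good, and so are extensions, by the snake lemma.
The module $(0,\K)$ is $t$-good if $(\K,V)$ is $(t+1)$-good.

We show by downward induction that $M^t$ and $(\K,V)$ are $t$-good. By the inductive hypothesis, $(0,\K)$ is both $t$-good and $(t+1)$-good.
Hence $F_{R_t}M^t$ is $(t+1)$-good, and $M^t$ is $t$-good. The module $(M^t_0,M^t_0\otimes V)$ is an extension of $M^t$ by copies of $(0,\K)$, so it
is $t$-good, and so is its summand $(\K,V)$. For $t=1$, injectivity gives the recursion $a_j=na_{j-1}-da_{j-2}$ for the dimensions.
\end{proof}

From now on, until the last step of Section~\ref{s5}, $n$ is sufficiently large and
\begin{equation}\label{stand}
3\leq k\leq2n,\qquad\delta=\phi_kn^2,\qquad d\in\{\lfloor\delta\rfloor,\lceil\delta\rceil\},\qquad d>n^2/4.
\end{equation}
All implied constants are absolute. Put $\vartheta=\frac\pi{k+1}$. Put $\kappa=1$ if $d\geq\delta$ and $\kappa=-1$ otherwise.
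A chain is {\it optimal} if $A_k({\bf R})=0$ (for $\kappa=1$) or $\dim A_k({\bf R})\leq a_k$ (for $\kappa=-1$).
Optimality is a Zariski open condition which depends only on the spans of the systems. It is preserved when each $R_t$ is replaced by
$(g_t\otimes g_{t+1})R_t$ with $g_1,\dots,g_k\in GL(V)$. Our aim is the following.

\begin{proposition}\label{key} Under the assumptions $(\ref{stand})$, there is a constant optimal chain.
\end{proposition}

Fix a chain $\bf R$. A system $R$ is a {\it $t$-tail with twist $g$} if $g$ rescales the letters and the chain
$$
(R_1,\dots,R_{t-2},(1\otimes g)R_{t-1},R,\dots,R)
$$
is optimal. Thus a $1$-tail is what we are looking for. If the monomials are given {\it heights} in a totally ordered set, we write $r\prec r'$
when every monomial of $r$ is lower than every monomial of $r'$. We call $r$ {\it level} if all its monomials have the same height.

\begin{lemma}\label{belt} Let $\bf R$ be an optimal chain with non-zero members. Let $\omega$ be an integer-valued function on the letters, and give $xy$ the height
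$(\omega(x),\omega(y))$, ordered lexicographically. Suppose that for $t_0\leq t\leq k-2$ the members $r$ of $R_t$ can be paired
with the members $r'$ of $R_{t+1}$ so that in each pair either $r\prec r'$, or $r=r'$ is level. Then there is a $t_0$-tail $R$
whose twist depends on a letter $x$ only through $\omega(x)$. The first letters of $R$ occur as first letters in $R_{t_0},\dots,R_{k-1}$, and $R$ contains, up to scalars,
all members that are always paired with themselves.
\end{lemma}

\begin{proof} Take an integer $\lambda\geq2$ exceeding all differences of values of $\omega$, and put $h(xy)=2\lambda\omega(x)+2\omega(y)$.
Number the members so that $r_{t,p}$ is paired with $r_{t+1,p}$, and fix $p$. If $r_{t,p}=r_{t+1,p}$, let $b_t$ be the value of $h$ on this member. Otherwise let $b_t$ be an
odd integer separating the values of $h$ on the two members. Put $b_{t_0-1}=-\infty$ and $b_{k-1}=\infty$, and let $\psi:\Z\to\Z$ be a convex function with slope
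$-\lambda^{k-t-1}$ on $[b_{t-1},b_t]$. Let $r_p(\epsilon)$ be the sum of the distinct members $r_{t,p}$, with each monomial multiplied by $\epsilon^{\psi(h)}$.

Let $g_tx=\epsilon^{2\lambda^{k-t}\omega(x)}x$. The map $g_t\otimes g_{t+1}$ multiplies a monomial by $\epsilon^{\lambda^{k-t-1}h}$, and $\psi(h)+\lambda^{k-t-1}h$
is minimal exactly on $[b_{t-1},b_t]$. So $(g_t\otimes g_{t+1})r_p(\epsilon)$, divided by a suitable power of $\epsilon$, is a polynomial in $\epsilon$ with constant term $r_{t,p}$.
By openness, for some non-zero $\epsilon\in\K$ the chain stays optimal when these elements replace the $r_{t,p}$. Now apply the maps $g_t^{-1}$ for $t\geq t_0$.
\end{proof}

\begin{lemma}\label{step} Let $R'$ be a $(t+1)$-tail with twist $g$, and let $X$ be a set of letters none of which is a first letter in $R'$.
Let $a$ be an integer-valued function on the letters outside $X$. For $x\notin X$, give $xy$ the height $(0,a(x))$ if $y\in X$ and $(1,a(x))$ if $y\notin X$,
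ordered lexicographically. Suppose that the members $r$ of $(1\otimes g)R_t$ can be paired with the members $r'$ of $R'$ so that, after rescaling $r$ and
deleting its monomials with first letter in $X$, either
\begin{itemize}\itemsep=-2pt
\item[\rm(a)] $r\prec r'$, or
\item[\rm(b)] $r=u+v$ and $r'=v+u'$, where $v\neq0$ is level and $u\prec v\prec u'$.
\end{itemize}
Then there is a $t$-tail $R$ whose twist depends on a letter $x\notin X$ only through $a(x)$. The first letters of $R$ occur as first letters in $R_t$ or $R'$, and
$R$ contains all level members that are paired with themselves.
\end{lemma}

\begin{proof} Put $w(xy)=2a(x)-B$ if $y\in X$ and $w(xy)=2a(x)$ otherwise. Here $B$ is even and so large that $w$ orders the monomials as the height does.
For each pair let $b$ be an odd integer separating the values of $w$ on $r$ and $r'$ in case (a), and let $b=w(v)$ in case (b). Put $v=0$ in case (a).
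Now extend $a$ to $X$ by a constant so negative that $b-w(xy)>B$ for all $x\in X$ and all these $b$.
Restore the deleted monomials. Let $r(\epsilon)$ be $r'$ plus the terms of $r-v$, each multiplied by $\epsilon^{b-w}$.

Let $g_1x=\epsilon^{2a(x)}x$, and let $g_2$ multiply the letters of $X$ by $\epsilon^{-B}$ and fix the others. The three elements
$\epsilon^{-b}(g_1\otimes g_2)r(\epsilon)$, $(g_2\otimes1)r(\epsilon)$ and $r(\epsilon)$ are polynomials in $\epsilon$ with constant terms $r$, $r'$ and $r'$.
Use them at position $t$, at position $t+1$ and at all later positions, respectively. For some $\epsilon\neq0$ the resulting chain is optimal. Applying $g_1^{-1}$ and
$g_2^{-1}$ to the $t$-th and $(t+1)$-st tensor factors shows that the $r(\epsilon)$ form a $t$-tail with twist $g_1^{-1}$.
\end{proof}

We need the following special case of the theorem of Baker and W\"ustholz \cite{bw}.

\begin{thmbw} There is an effective absolute constant $C$ with the following property. Let $\alpha_1,\alpha_2\notin\{0,1\}$ lie in a number field of degree at most $2$, and let the
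coefficients of their minimal polynomials over $\Z$ be bounded by $H_1,H_2\geq3$ in absolute value. Let $b_1,b_2$ be integers bounded by $B\geq3$ in absolute value.
If $\Lambda=b_1\log\alpha_1+b_2\log\alpha_2\neq0$, with principal values of the logarithms, then $\log|\Lambda|\geq-C\log H_1\log H_2\log B$.
\end{thmbw}

\begin{lemma}\label{baker} If $d\neq\delta$, then $|d-\delta|\geq n^{-O(\log n)}$.
\end{lemma}

\begin{proof} Write $d=\frac{n^2}4\cos^{-2}\psi$ with $0<\psi<\frac\pi2$. The number $\alpha=e^{2i\psi}$ is a root of $dx^2-(n^2-2d)x+d$.
Apply Theorem~BW to $(k+1)\log\alpha-2\log(-1)=2i(k+1)(\psi-\vartheta)$ to get $|\psi-\vartheta|\geq n^{-O(\log n)}$.
Finally, $|d-\delta|=\frac{n^2}4|\tan^2\psi-\tan^2\vartheta|\geq\frac{n^2}4\vartheta|\psi-\vartheta|\geq|\psi-\vartheta|$.
\end{proof}

\section{An optimal chain}\label{s3}

For $1\leq t\leq k$ put $\mu_t=\sqrt\delta\,\sin(t+1)\vartheta/\sin t\vartheta$. Then
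$$
n=\mu_1>\dots>\mu_{k-1}=\delta/n>n/4,\qquad\mu_k=0,\qquad c_t:=\delta/\mu_t=n-\mu_{t+1}>n/4\quad(t<k).
$$
The identities $\mu_t-\mu_{t+1}=\sqrt\delta\sin^2\vartheta/(\sin t\vartheta\,\sin(t+1)\vartheta)$ and $\mu_t-\frac n2=\frac n2\tan\vartheta\cot t\vartheta$ give
\begin{equation}\label{drift}
\mu_t-\mu_{t+1}\geq\frac n{2t(t+1)},\qquad\mu_{k-2}-\mu_{k-1}\geq\frac n{12},\qquad\Bigl|\mu_t-\frac n2\Bigr|\leq\frac n{\min(t,k+1-t)}.
\end{equation}
Put $\eta=|d-\delta|$. By Lemma~\ref{baker} we can fix an integer $L\geq6$, $L=O(\log n)$, such that $\eta(n/4)^{L-2}\geq1$ unless $\eta=0$. If $\eta=0$, then $\phi_k$ is rational, so $k\in\{3,5\}$. Put
$$
\ell=\lceil\log_2n\rceil,\qquad\rho=L\ell,\qquad z=20\rho^2,\qquad m_t=\lfloor\mu_t\rfloor-4\rho.
$$

\subsection{Forests}

We construct forests $\Gamma_1,\dots,\Gamma_{k-1}$, whose vertices will form bases of the spaces $M^t_0$. Their edges are called {\it links}. One end of a link is its {\it guest} and the other is its {\it host}.

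Each link of $\Gamma_t$ has a {\it type} $\tau=(v,i)$ with $0\leq v<\ell$ and $0\leq i\leq\min(L-1,t-2)$. Each type has a {\it flow} $\theta(\tau)\in[0,\frac12]$. At position $t$ we put $\theta(v,0)=\|2^v\mu_t\|$.
If $i<L-1$ and $t\leq k-2$, then $\tau=(v,i)$ has a {\it successor} $\tau'=(v,i+1)$ at position $t+1$, with $\theta(\tau')=\|c_t\theta(\tau)\|$. Put $\iota(\tau)=1$ if $\tau$ has a successor and $\{c_t\theta(\tau)\}>\frac12$,
and $\iota(\tau)=0$ otherwise.

A vertex meets at most one link of each type. Its {\it kind} $\alpha$ records three things: its number of children $N_\alpha$; its {\it depth}, truncated at $2L$; and the function $\chi_\alpha$, where $\chi_\alpha(\tau)$ is
$1$, $-1$ or $0$ according as the vertex is the guest of a link of type $\tau$, the host of one, or neither. Put
$$
f_\alpha=\sum_\tau\chi_\alpha(\tau)\theta(\tau),\qquad\sigma_\alpha=\mu_t-N_\alpha-f_\alpha.
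$$
There are at most $\rho$ types, so $|f_\alpha|\leq\rho/2$.

The forest $\Gamma_1$ is a single vertex of depth 0 with $n$ children. The vertices of $\Gamma_{t+1}$ are the children of the vertices of $\Gamma_t$. One child of a vertex of kind $\alpha$ is its {\it hub}, whose depth exceeds
that of the parent by one. The other children have depth 0 and are numbered $1,\dots,N_\alpha-1$. The links of $\Gamma_{t+1}$ are as follows.
\begin{itemize}\itemsep=-2pt
\item Let $2^v$ be the largest power of 2 dividing $j$. Child $j$ is joined by a link of type $(v,0)$ to child $j+2^v$, or to the hub if $j+2^v\geq N_\alpha$. Child $j$ is the guest of this link if $\{2^v\mu_{t+1}\}\leq\frac12$, and its host otherwise.
\item A link of $\Gamma_t$ whose type $\tau$ has a successor yields a link of type $\tau'$ between the hubs of its ends. The roles of guest and host are exchanged if $\iota(\tau)=1$, and kept otherwise.
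\end{itemize}
The links of the first sort form a tree on the children of each vertex (the tree of \cite{fen}), so $\Gamma_{t+1}$ is a forest. Child $j$ meets one link of each type $(u,0)$ with $u\leq v$, and for this child
$f\equiv2^v\mu_{t+1}-\sum_{u<v}2^u\mu_{t+1}=\mu_{t+1}$ modulo 1. We give it $\mu_{t+1}-f$ children. Thus its kind depends only on $v$ and has $\sigma=0$.

The hub meets a link of type $(v,0)$ for each non-zero binary digit of $N_\alpha-1$, together with the inherited links. Its kind is denoted by $\alpha^+$, and it remains to choose $N_{\alpha^+}$. Put
$$
d_\alpha=\sum_{\text{children}}(n-N)+\sum_\tau\chi_\alpha(\tau)\bigl(\lfloor c_t\theta(\tau)\rfloor+\iota(\tau)\bigr).
$$
For each child, $n-N=c_t+f+\sigma$, and the links between the children cancel in the sum of the $f$. If $\tau$ has a successor, then
$\chi_\alpha(\tau)(\lfloor c_t\theta(\tau)\rfloor+\iota(\tau))+\chi_{\alpha^+}(\tau')\theta(\tau')=\chi_\alpha(\tau)c_t\theta(\tau)$. Hence, whatever $N_{\alpha^+}$ is,
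\begin{equation}\label{balance}
d-d_\alpha=\sigma^*-\sigma_{\alpha^+},\quad\text{where}\quad\sigma^*=d-\delta+c_t\sigma_\alpha+\sum_{\tau=(v,L-1)}\chi_\alpha(\tau)\{c_t\theta(\tau)\}.
\end{equation}
If $\kappa\sigma^*\leq2\rho$, we choose $N_{\alpha^+}$ so that $d_\alpha=d$. Otherwise we put $N_{\alpha^+}=\lfloor\mu_{t+1}\rfloor-\kappa\rho$ and call $\alpha^+$ {\it saturated}. In that case $1\leq\kappa\sigma_{\alpha^+}\leq2\rho$.

\begin{lemma}\label{kinds} At each position there are at most $2\rho+1$ kinds. Each satisfies $0\leq\kappa\sigma_\alpha\leq2\rho$, and $\kappa\sigma_\alpha\geq1$ if its depth is at least $L-1$. For $t\leq k-2$,
\begin{equation}\label{slack}
\kappa(d-d_\alpha)\geq0,\qquad d-d_\alpha=c_t\sigma_\alpha+O(\rho),\qquad\kappa(d-d_\alpha)\geq n/5\ \text{ if the depth is at least }L-1.
\end{equation}
\end{lemma}

\begin{proof} A vertex of depth $D$ meets only links of types $(v,i)$ with $i\leq D$. So the last sum in (\ref{balance}) vanishes for $D<L-1$, and it is always at most $\ell$ in absolute value.
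By induction, $\kappa\sigma_\alpha\geq\min(1,\eta(n/4)^{D-1})$ for $1\leq D\leq L-1$. If $\eta=0$, the depth never exceeds 3. Otherwise $\kappa\sigma_\alpha\geq1$ at depth $L-1$. From that depth on,
$\kappa\sigma^*\geq n/4-\ell>2\rho$ and the hub is saturated. This proves the inequalities.

The kind of a vertex of depth $D$ is determined by the kind of its last ancestor of depth 0, so there are at most $\ell$ kinds of each depth below $2L$.
The links at a vertex of depth at least $2L$ are determined by the numbers of children of its last $L$ ancestors, all of which are saturated. So all such vertices are of the same kind.
\end{proof}

\subsection{Relations}

Fix a set $\Xi=\{\xi_1,\dots,\xi_L\}$ of letters. At each position $t\leq k-1$ we choose a basis of $V$, whose elements are called {\it symbols}. Of these, $m_t$ are {\it common}, $z$ are {\it private} ($4\rho$ if $t=1$), and the rest are {\it dead}.
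For $t\geq2$ the letters of $\Xi$ are among the dead symbols, and all but $O(1)$ dead symbols are letters. At position $k$ the symbols are the letters.

The children of a vertex of kind $\alpha$ are labelled by symbols. The common symbols label the children $1,\dots,m_t$. The other $N_\alpha-m_t$ children, including the hub, have private {\it labels}.
For each $\tau$ with $\chi_\alpha(\tau)=-1$, a different private label, not that of the hub, is declared the {\it host symbol} $y_\tau$ of $\alpha$. For each $\tau$ with $\chi_\alpha(\tau)=1$, the kind $\alpha$ receives one more private symbol, the
{\it guest symbol} $y_\tau$. Different kinds use disjoint sets of private symbols. This is possible because $\frac32\rho\leq N_\alpha-m_t\leq7\rho$, and for $t\geq2$ it leaves more than $2L$ private symbols {\it unused}.

We say that a module $M$ is {\it modelled on} $\Gamma_t$ if the following hold. The vertices form a basis of $M_0$, and their children form a basis of $M_1$. For a label $y$ of a vertex $e$, the product $ey$ is the child labelled $y$.
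For a link, the guest times its guest symbol equals the host times its host symbol. All other symbols outside $\Xi$ act on $e$ by zero. The module $M^1=(\K,V)$ is modelled on $\Gamma_1$.

For a kind $\alpha$ at position $t$ we define a list $W_\alpha\subset V\otimes V$, whose first symbols are taken at position $t$ and whose second symbols at position $t+1$.
For each type $\tau$, fix a set $D_\tau$ of $\lfloor c_t\theta(\tau)\rfloor$ letters outside $\Xi$, which are dead symbols at position $t+1$ if $t\leq k-2$. For $t\leq k-2$ the list is formed by four rules.
\begin{itemize}\itemsep=-2pt
\item[(W1)] Include $yu$ for each label $y$ and each symbol $u$ that is neither a label nor a guest symbol of the child $y$.
\item[(W2)] Include $yu-y'u'$ for each link between two children $y$ and $y'$, where $u$ and $u'$ are the guest and host symbols of this link.
\item[(W3)] For $u\in D_\tau$, add $y_\tau u$ if $\chi_\alpha(\tau)=1$ and remove $y_\tau u$ if $\chi_\alpha(\tau)=-1$.
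\item[(W4)] If $\chi_\alpha(\tau)\neq0$ and $\tau$ has a successor, add $y_\tau\xi_1-hu$, where $h$ labels the hub and $u$ is the guest or host symbol of $\alpha^+$ for $\tau'$. If $\chi_\alpha(\tau)=-1$, also remove $y_\tau\xi_1$.
\end{itemize}
This list has $d_\alpha$ elements.

For $t=k-1$, start with all $yu$, where $y$ is a label and $u$ is a letter. Apply (W3), and remove $y_\tau\xi_1$ for every host symbol. Give the guest of a link of type $\tau$ the {\it share} $\{n\theta(\tau)\}$, and its host the share
$1-\{n\theta(\tau)\}$. Let $S_\alpha$ be the total share of a vertex of kind $\alpha$. Add $\lceil S_\alpha\rceil$ (if $\kappa=1$) or $\lfloor S_\alpha\rfloor$ (if $\kappa=-1$) linear combinations of the elements $y_\tau\xi_1$ with $\chi_\alpha(\tau)\neq0$,
choosing a coefficient matrix all of whose minors are non-zero. Let $d_\alpha$ be the length of this list. The number of its monomials is $d-(S_\alpha+d-\delta+n\sigma_\alpha)$, so (\ref{slack}) holds for $t=k-1$ too.

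For every $t$ we allow an {\it alteration}: a monomial $y\xi_j$ of the list with $j\geq2$ may be replaced by $y\xi_j-y'u$, where $y'$ is zero or a label other than a host symbol, and $u$ is a combination of symbols outside $\Xi$.

The {\it restriction} to $\alpha$ of an element of $V\otimes V$ is obtained by deleting the terms whose first symbol is not a label or guest symbol of $\alpha$. A system $R_t$ {\it realises} the lists if, for every $\alpha$,
the restrictions of its members span ${\rm span}\,W_\alpha$ (for $\kappa=1$) or are linearly independent elements of ${\rm span}\,W_\alpha$ (for $\kappa=-1$). For $t\geq2$ we also require that no letter of $\Xi$ occurs in $R_t$ as a first symbol.

\begin{lemma}\label{opt} If every $R_t$ realises the lists, then the chain $\bf R$ is optimal.
\end{lemma}

\begin{proof} Let $M^t$ be modelled on $\Gamma_t$. Consider the elements $e\cdot w\in M^t_1\otimes V$, where $e$ is a vertex and $w$ belongs to the list of its kind. By (W3), each monomial removed at the host of a link is supplied by the guest.

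Let $t\leq k-2$. The two elements (W4) at the ends of a link express the host's child times $\xi_1$ through labels, and they impose the relation required for the link between the hubs.
Thus the elements $e\cdot w$ correspond bijectively to the pairs consisting of a vertex of $\Gamma_{t+1}$ and a symbol which is not one of its labels, and they express these pairs through the pairs with labels. They are therefore linearly independent,
and the quotient by them gives a module $M^{t+1}$ modelled on $\Gamma_{t+1}$. Alterations change only the action of $\Xi$.

Let $t=k-1$. Alterations do not change the span of a list. The monomials give distinct basis vectors of $M^t_1\otimes V$, and one basis vector is left for each link, namely the host's child times $\xi_1$. The shares form a fractional assignment of links to their ends.
Since the incidence matrix of a bipartite graph is totally unimodular, each link can be assigned to one end so that a vertex of kind $\alpha$ receives $\lfloor S_\alpha\rfloor$ or $\lceil S_\alpha\rceil$ links.
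As $\Gamma_t$ is a forest, its vertices can be ordered so that the chosen end of each link precedes the other end. The matrix of the remaining elements $e\cdot w$ is then block triangular, and its diagonal blocks have maximal rank.
So the elements $e\cdot w$ span $M^t_1\otimes V$ if $\kappa=1$, and they are independent if $\kappa=-1$.

For $\kappa=1$ we conclude that $F_{R_t}M^t=M^{t+1}$ for $t\leq k-2$, and that $A_k({\bf R})=0$. For $\kappa=-1$ we apply Lemma~\ref{inj}.
\end{proof}

Systems realising the lists are built as follows. The elements of $W_\alpha$ that involve a common first symbol are indexed independently of $\alpha$, and their terms with common first symbols do not depend on $\alpha$.
For each of them take one {\it common member}, which consists of these terms and of the private terms, if any, for all $\alpha$.

Next bring each list to length $d$. If $\kappa=1$, pad it with zeros. If $\kappa=-1$, remove $d_\alpha-d$ monomials with private first symbols. There are enough of them, since in this case $N_\alpha-m_t\geq|\sigma_\alpha|+\frac72\rho$.
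Number the remaining private elements of each list in any way, and let the $p$-th {\it private member} be the sum over $\alpha$ of the $p$-th elements. No member is zero, because $d_\alpha=d$ for the kinds of depth 0.

\section{A specific choice of symbols}\label{s4}

Put $t_0=L+3$. Positions $t\geq t_0$ will be treated by Lemma~\ref{belt} and earlier positions by Lemma~\ref{step}. Besides $\Xi$, fix disjoint sets of letters
$$
\Sigma=\{p_1,\dots,p_L,q_1,\dots,q_L\},\qquad\{p_{L+2}\},\qquad\{y_0\},\qquad T\ \text{ with }\ |T|=\lceil n/6\rceil,
$$
and write $p_{L+1}=q_L$. Expressions involving undefined indices are to be ignored. At each position, the private symbols will span the same space as a set $Z_t\supset\Sigma$ of letters.

\subsection{Late positions}

Suppose that $k>t_0$. Split the positions $t_0,\dots,k-1$ into {\it runs} of at most $\sqrt n$ consecutive positions on which $m_t$ is constant. By (\ref{drift}), $m_t$ takes $O(\sqrt n)$ values, so $O(\sqrt n)$ runs suffice.
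Let $Q_t$ be the number of runs that contain $t$ or come after it, and put
$$
J_t=\lceil zQ_tnm_t/\delta\rceil,\qquad J=J_{t_0}+1=O(z\sqrt n).
$$
Then $J_t$ is constant on runs and non-increasing, and
\begin{equation}\label{cj}
c_tJ_t=zQ_tn+O(n).
\end{equation}
Arrange the letters in five consecutive blocks
$$
X_{t_0}\ <\ U\ <\ Z\cup\Xi\ <\ Y\ <\ S,\qquad|U|=|S|=J,\quad|Z|=z,\quad|Y|=m_{t_0}-J.
$$
Here $\Sigma\subset Z$, and $T\cup\{p_{L+2},y_0\}$ forms the top of $Y$. Let $\omega$ be constant on $Z\cup\Xi$ and otherwise strictly increasing along this order.

At a position $t\geq t_0$ put $Z_t=Z$. The common symbols are the top $J_t$ letters of $U$, the top $m_t-J$ letters of $Y$ and the bottom $J-J_t$ letters of $S$, numbered in increasing order.
Let $y_t^-$ be the highest of the other letters of $U$, and $y_t^+$ the lowest of the other letters of $S$. The dead symbols are $y_t^--y_0$, $y_t^+-y_0$ and all remaining letters.
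Let $C_{L+2}$ consist of the lowest $\lfloor n^{3/4}\rfloor$ letters of $Y$. By (\ref{drift}), they are dead at all positions $t$ with $t_0<t<k$.

\subsection{Early positions}

If $k\leq t_0$, let $X_k$ consist of all letters outside $\Xi\cup\Sigma\cup T\cup\{p_{L+2},y_0\}$. In either case choose sets
$$
\varnothing=X_1\subset X_2\subset\dots\subset X_{\min(t_0,k)},\qquad|X_t|=n-m_t-z-L\quad\text{for }2\leq t<\min(t_0,k).
$$
By (\ref{drift}), each difference $X_{t+1}\setminus X_t$ has far more than $10z$ elements. For $t<\min(t_0,k)$, let $Z_t$ consist of $\Sigma$ and letters of $X_{t+1}\setminus X_t$. The one exception is that $Z_{L+2}$ also contains $p_{L+2}$, as an unused symbol.
For $t\geq2$ the dead symbols are the letters of $X_t\cup\Xi$. All other letters are common. For $t\leq\min(L+1,k-2)$, choose a set $C_t\subset X_{t+2}\setminus X_{t+1}$ of $10z$ letters which contains $Z_{t+1}\cap X_{t+2}$.

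\subsection{Private symbols and protected members}

For $t\leq L+1$, call the unique kind of depth $t-1$ {\it leading}. For every kind $\alpha$ and every $s\in\Sigma$ we define $s_\alpha$, which is either 0 or a private label of $\alpha$. The non-zero $s_\alpha$ are distinct for distinct $s$ and are not host symbols.
Each $s_\alpha$ is non-zero and is not the label of the hub, with the following exceptions.
\begin{itemize}\itemsep=-2pt
\item For the leading kind, $(q_{t-1})_\alpha=0$, and $(p_t)_\alpha$ labels the hub if $t\leq L$.
\item For the other kinds, $(p_t)_\alpha=0$ if $t\leq L+1$.
\item For a kind of depth $D\leq t-3$, $(p_{D+2})_\alpha$ labels the hub if $D+2\leq L$. Also $(q_{D+1})_\alpha=0$ if $D+1<L$, or if $D+1=L$ and $\kappa=1$.
\end{itemize}
The private symbols at position $t$ are the letters of $Z_t\setminus\Sigma$ and, for $s\in\Sigma$, the vectors
$$
s^\circ=s-\sum_{\alpha\ \text{not leading}}s_\alpha .
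$$
The non-zero $s_\alpha$ in this sum are taken among the letters of $Z_t\setminus\Sigma$. If there is a leading kind $\alpha$ and $s_\alpha\neq0$, we take $s_\alpha=s^\circ$. Otherwise $s^\circ$ is unused.
Thus the letter $s$ acts on a vertex of kind $\alpha$ as $s_\alpha$ does. Note that $p_t^\circ=p_t$ at position $t\leq L+1$.

Put
$$
\gamma_1=p_1q_1,\qquad\gamma_j=q_{j-1}\xi_j-p_jq_j\quad(2\leq j\leq L),
$$
omitting $\gamma_L$ if $\kappa=-1$. The set $\Pi_t$ of {\it protected} elements consists of the following, for all $j<t$ with $j\leq L+2$:
$$
\gamma_j,\qquad p_jx\quad(x\in C_j\cup\Xi),\qquad yx\quad(y\in T,\ x\in C_j).
$$

\begin{lemma}\label{prot} The system $R_t$ can be built so that it contains $\Pi_t$, and also $\gamma_t$ if $t\leq k-2$.
\end{lemma}

\begin{proof} The monomials with first letter in $T\cup\{p_{L+2}\}$ are common members. For each of the other elements we check that its restriction to any kind $\alpha$ can take the place of a private element of the list $W_\alpha$, or of a padding zero.
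Different elements will take different places. We then build the private members from what is left of the lists.

The restriction of $p_jx$ is a monomial of the list, unless $\kappa=1$, $j=L+1$ and $\alpha$ has depth $L-1$. In that case it is zero, and by (\ref{slack}) there are enough padding zeros.

If $j\geq2$ and $(q_{j-1})_\alpha\neq0$, the restriction of $\gamma_j$ is an alteration of the monomial $(q_{j-1})_\alpha\xi_j$. Otherwise it is $\pm(p_j)_\alpha q_j$, and there are three possibilities.
First, $j=t$ and $\alpha$ is leading. Second, $j=1<t$. Third, $2\leq j<t$ and $\alpha$ has depth $j-2$. In these cases $(p_j)_\alpha$ labels, respectively, the leading hub, a child of depth 0, or a hub of depth $j-1$.
For $t\leq k-2$, the kind $\beta$ of this child satisfies $(q_j)_\beta=0$ in each case. So $(p_j)_\alpha q_j$ is a sum of monomials (W1) and can replace $(p_j)_\alpha q_j^\circ$. For $t=k-1$ it is itself a monomial of the list.
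\end{proof}

We make three more choices.

\smallskip
(i) If $\kappa=-1$ and $t=L\leq k-2$, the leading kind has depth $L-1$, so some monomials are removed from its list. We let $p_Lq_L^\circ$ be one of them.

\smallskip
(ii) Let $t_0\leq t\leq k-2$. Let $E$ be the set of letters outside $\Xi$ that are dead symbols at position $t+1$, ordered by $\omega$. Then $|E|=c_t+O(z)$. We spread each $D_\tau$ evenly over $E$, so that every initial segment of $E$ contains
its proportional number of elements of $D_\tau$ up to $O(1)$. We spread the second letters of the removed monomials evenly in the same sense, and we assign the padding zeros evenly to the letters of $E$.
Put $\nu_t=\mu_t-m_t$. The number of private entries of a list that belong to the first $i$ letters of $E$ is then
$$
(N_\alpha-m_t+f_\alpha)i+\sigma_\alpha i+O(\rho z)=\nu_ti+O(\rho z),
$$
by (\ref{slack}). Only $O(\rho z)$ private entries are protected or do not belong to a letter of $E$. We number these first, and the others in the order of their letters. Consequently, the $p$-th private member, for $p$ beyond the first $O(\rho z)$, involves
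only second letters whose numbers $i$ in $E$ satisfy $\nu_ti=p+O(\rho z)$.

\smallskip
(iii) Let $t\geq t_0$. Put $I_t=0$ at the start of a run, and $I_{t+1}=I_t+z^2+\lceil J(c_{t+1}-c_t)\rceil$ within it. Since $c_{t+1}-c_t\leq8(\mu_t-\mu_{t+1})$, we have $I_t\leq n/5$. Fix letters $x_1,\dots,x_{\lfloor n/5\rfloor}$ in $X_{t_0}$.
In $R_t$ replace the member $y_0x_i$ by $y_t^+x_i$ if $i\leq I_t$, and by $y_t^-x_i$ otherwise. This does not change the restrictions.

\smallskip
By Lemma~\ref{opt}, the resulting chain $\bf R$ is optimal.

\section{Proof of Theorems~\ref{main} and~\ref{anick}}\label{s5}

\begin{lemma}\label{late} If $k>t_0$, then $\bf R$ and $\omega$ satisfy the hypothesis of Lemma~$\ref{belt}$, with the elements of $\Pi_{t_0}$ always paired with themselves.
\end{lemma}

\begin{proof} Fix $t$ with $t_0\leq t\leq k-2$. The elements of $\Pi_{t_0}$ are level. Pair every level member that lies in both $R_t$ and $R_{t+1}$ with itself, and call the other members {\it moving}.
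Sort the moving members of $R_t$ by their highest monomials, sort those of $R_{t+1}$ by their lowest monomials, and pair them in this order. Let $h$ be the lowest height of a moving member of $R_{t+1}$. It suffices to show that
\begin{equation}\label{hall}
\begin{array}{l}\text{the moving members of $R_t$ lying entirely below $h$ are at least as numerous}\\ \text{as the moving members of $R_{t+1}$ having a monomial of height at most $h$.}\end{array}
\end{equation}
Let $x$ be the first letter of a monomial of height $h$ in that member. Let $B_t$ be the number of members of $R_t$ all of whose first letters are below $x$, and define $B_{t+1}$ likewise. The members paired with themselves cancel in $B_t-B_{t+1}$.

At most $2\ell$ links leave an interval $I$ of common children of a vertex. Since each of these children has $n-N=c_t+f$, the number of members with a first letter in $I$ is $c_t|I|+O(\ell)$, and only $O(\ell)$ of them also have a first letter outside $I$.
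Hence, before the replacement (iii),
\begin{equation}\label{rows}
\begin{array}{ll}B_t=c_t\cdot\#\{\text{common letters below $x$}\}+O(\ell)&\text{if $x\in U\cup Z$},\\
d-B_t=c_t\cdot\#\{\text{common letters not below $x$}\}+O(\ell)&\text{if $x\in Y\cup S$}.\end{array}
\end{equation}

{\it Case 1: $t$ and $t+1$ lie in different runs.} If $x$ is above $y_t^+$, all members of $R_t$ lie below $h$, and (\ref{hall}) is clear. Suppose not. The replacement (iii) changes the counts by $O(n)$.
If $x\in U\cup Z$ and $i$ letters of $U$ are not below $x$, then $B_t-B_{t+1}=c_t(J_t-i)-c_{t+1}(J_{t+1}-i)+O(n)$. If $x\in Y\cup S$, the number of common letters not below $x$ grows by $J_t-J_{t+1}$ from $t$ to $t+1$.
As $c_t<c_{t+1}$, in both cases (\ref{rows}) and (\ref{cj}) give
$$
B_t-B_{t+1}\geq c_tJ_t-c_{t+1}J_{t+1}-O(n)=zn-O(n).
$$
Only $O(\rho n)$ members of $R_{t+1}$ have a first letter with the same value of $\omega$ as $x$. Since $z=20\rho^2$, (\ref{hall}) follows.

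{\it Case 2: $t$ and $t+1$ lie in the same run.} By (\ref{drift}), $t+2\leq k-1$. We have $\mu_{t+1}-\mu_{t+2}=c_{t+1}-c_t\leq8$, and so $J_{t+1}-J_{t+2}=O(z)$. Thus the sets of dead symbols at positions $t+1$ and $t+2$ differ in $O(z)$ elements.
Therefore a given common letter is a first letter in only $O(z)$ moving members of either system.

No moving member of $R_{t+1}$ begins with $y_t^-$. If $x=y_t^+$, all moving members of $R_t$ lie below $h$. Otherwise $x$ is common or lies in $Z$. Then (iii) increases $B_t-B_{t+1}$ by $I_{t+1}-I_t$, and (\ref{rows}) gives
$$
B_t-B_{t+1}\geq I_{t+1}-I_t-J(c_{t+1}-c_t)-O(\ell)\geq z^2-O(\ell).
$$
This proves (\ref{hall}) when $x$ is common. If $x\in Z$, let $i$ be the number of letters of $E$ below the second letter of our monomial. By (ii), at least $\nu_ti-O(\rho z)$ private members of $R_t$ lie entirely below $h$, and at most $\nu_{t+1}i+O(\rho z)$
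private members of $R_{t+1}$ have a monomial of height at most $h$. Since $\nu_{t+1}<\nu_t$ and $\rho z=o(z^2)$, (\ref{hall}) follows again.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{key}$] We show by downward induction on $t\leq\min(t_0,k-1)$ that there is a $t$-tail with the following properties. It contains $\Pi_t$, it has no first letters in $X_t$, and its twist multiplies $\xi_j$ and $q_j$ by the same scalar for each $j$.
If $k>t_0$, the induction starts at $t_0$ by Lemmas~\ref{late} and~\ref{belt}. Otherwise it starts with the $(k-1)$-tail $R_{k-1}$.

Let $R'$ be such a $(t+1)$-tail with twist $g$, and put $X=X_{t+1}$. The map $1\otimes g$ only rescales the elements of $\Pi_{t+1}$. Call the part of an element with second letters in $X$ its {\it $X$-part}.
We have $|X|\leq c_t$ and $n-|X|\leq\mu_{t+1}+O(z\sqrt n)$. So (\ref{drift}) gives
$$
d-|X|(n-|X|)\geq c_t\bigl(\mu_t-\mu_{t+1}-O(z\sqrt n)\bigr)-1\geq\frac{n^2}{9t(t+1)}\geq|\Pi_{t+1}|.
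$$
By openness, we may replace the members of $R'$ outside $\Pi_{t+1}$ by generic elements with first letters outside $X$. The $X$-parts of the members then span all $yx$ with $y\notin X$ and $x\in X$.
After an invertible linear change of the members that fixes $\Pi_{t+1}$, each such $yx$ is the $X$-part of exactly one member, and the other members have zero $X$-part.

Define $a$ as follows. It takes its largest value on $p_t$, $q_{t-1}$ and $\xi_{t-1}$, and its smallest value on the other letters of $\Sigma\cup\Xi$. The remaining letters outside $X$ are common at position $t$; we call them {\it intermediate}.
They get distinct values in between, with $T$ on top. We now pair the members of $(1\otimes g)R_t$ with those of $R'$ as Lemma~\ref{step} requires.

\smallskip
1. The elements of $\Pi_t$, and $\gamma_t$, are level. We pair them with themselves.

2. A monomial $yx$ with $y$ intermediate and $x\in X$ is a member of $R_t$, and it occurs in no other member. We pair it with the member of $R'$ whose $X$-part is $yx$. This pair is of the form (b).

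3. Apart from $\gamma_t$, a first letter with the largest value of $a$ can occur only for $t\leq L$. It is then $p_t$, the label of the hub of the leading kind, and it comes from the list of that kind. For this hub every $s^\circ$ except $q_t^\circ$ is a label and not a host symbol.
The monomial $p_tq_t^\circ$ was replaced by $\gamma_t$ or removed in (i). Hence a member containing some $p_tx$ with $x\notin X$ contains only one such monomial, and $x\in(Z_{t+1}\setminus\Sigma)\cup\Xi\subset C_t\cup\Xi$. Different members have different $x$.
We pair this member with $p_tx\in\Pi_{t+1}$. This pair is of the form (b).

4. Consider the other members that have a first letter outside $X$. If such a member contains some $yx$ with $y$ intermediate and $x\notin X$, charge it to the highest such $y$. The number of members charged to one letter is at most the number of non-common symbols outside $X$ at position $t+1$.
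This is $z+L$ for $t\leq L+1$, and $z+L+J$ for $t=L+2$. The uncharged members have a first letter in $\Sigma\cup\Xi$, and there are $O(Ln)$ of them.

Number the intermediate letters $1,2,\dots$ from the top, and give $p_t$ the number 0. Pair the members charged to letter number $i$ with monomials $y'x\in\Pi_{t+1}$, where $x\in C_t$ and $y'$ is letter number $\lfloor i/6\rfloor$, so that $y'\in T\cup\{p_t\}$.
Pair the uncharged members with monomials $y'x$, where $y'\in T$ and $x\in C_t$, using $O(L)$ for each $y'$. Together with step 3, each $y'$ needs at most $6(z+L)+O(L)$ letters of $C_t$ for $t\leq L+1$, and $O(J)$ for $t=L+2$. So $C_t$ is large enough. These pairs are of the form (a).

5. All first letters of the remaining members lie in $X$. We pair them arbitrarily with the remaining members of $R'$. These pairs are trivially of the form (a).

\smallskip
Lemma~\ref{step} now gives a $t$-tail containing $\Pi_t$ and having no first letters in $X_t$. Its twist has the required property because $a(\xi_j)=a(q_j)$. For $t=1$ we obtain a constant optimal chain.
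\end{proof}

\begin{proof}[Proof of Theorems~$\ref{main}$ and~$\ref{anick}$] The case $d\leq n^2/4$ is due to Anick \cite{ani2}, and the case $d=n^2$ is trivial. Let $n^2/4<d<n^2$, and let $k\geq3$ be minimal with $d\geq\phi_kn^2$.
We have $d\geq\frac{n^2}4+\frac34$, while $\phi_{2n}n^2-\frac{n^2}4=\frac{n^2}4\tan^2\frac\pi{2n+1}$ tends to $\frac{\pi^2}{16}<\frac34$. So $k\leq2n$ for large $n$. By Corollary~GS, the required Hilbert series is equivalent to the two Zariski open conditions
$$
A_k=0\qquad\text{and}\qquad\dim A_{k-1}\leq a_{k-1}.
$$
As $\K$ is infinite, it is enough to satisfy them separately.

For the first, apply Proposition~\ref{key} with $\lceil\phi_kn^2\rceil\leq d$ relations and add arbitrary further relations. The second is trivial for $k=3$. For $k\geq4$, apply Proposition~\ref{key} to $k-1$ and $d'=\lfloor\phi_{k-1}n^2\rfloor\geq d$.
By Corollary~GS, the resulting algebra $A'$ has $\dim A'_j=n\dim A'_{j-1}-d'\dim A'_{j-2}$ for $2\leq j\leq k-1$. So $\partial$ is injective on the modules $M^t=(A'_{t-1},A'_t)$ for $t\leq k-2$.
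Keep only $d$ of the relations of $A'$. The hypotheses of Lemma~\ref{inj}, with $k-1$ in place of $k$, hold for these modules and the smaller system. Hence $\dim A_{k-1}=a_{k-1}$.
This proves Theorem~\ref{anick}, and Theorem~\ref{main} follows.
\end{proof}

\section{Concluding remarks and open questions}

Both theorems remain true over finite fields that are large enough in terms of $n$. Indeed, for $d>n^2/4$ the two open conditions above follow from the non-vanishing of two minors, whose degrees in the coefficients of the relations are bounded in terms of $n$.
By Theorem~\ref{anick} over the algebraic closure, the minors can be chosen to be non-zero polynomials. Our degenerations give no information over small fields, where the theorem of \cite{ns5} still applies.

\begin{question} Do Theorems~$\ref{main}$ and~$\ref{anick}$ hold over every field?
\end{question}

The size of $n_0$ comes mainly from the constant in Theorem~BW. We use that theorem only to show that $\phi_kn^2$ is not extremely close to an integer, so that links can be discarded after $O(\log n)$ generations.
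It follows from Theorem~\ref{anick} that the Anick conjecture over infinite fields can fail for at most finitely many pairs $(n,d)$. These pairs are far too numerous to be checked by computer.

\begin{question} Can one take $n_0=1$?
\end{question}

\end{document}
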